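\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[parfill]{parskip}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prob}{Prob}

\title{A non-exact group of permutations of the integers with bounded displacement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated, residually finite group without Yu's property A which acts faithfully on the integers by permutations of bounded displacement. The construction is explicit and uses no small cancellation theory. It follows that the wobbling group of $\Z$ is not exact, and that there are non-exact topological full groups of $\Z$-subshifts and of free minimal $\Z^2$-actions on the Cantor set.
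\end{abstract}

\maketitle

A countable group is \emph{exact} if its reduced $C^*$-algebra is exact. By work of Guentner and Kaminker \cite{GK} and Ozawa \cite{Oz}, this is equivalent to Yu's property A \cite{Yu}, which we use in the following form \cite{HR}.

\begin{defn}\label{defA}
A group $G$ with a finite symmetric generating set $\Sigma$ has \emph{property A} if for every $\varepsilon>0$ there are a finite set $F\subset G$ and a map $f:G\to\Prob(G)$ such that $f(\gamma)$ is supported in $\gamma F$ and $\|f(\gamma z)-f(\gamma)\|_1\le\varepsilon$ for all $\gamma\in G$ and $z\in\Sigma$.
\end{defn}

Groups without property A are hard to find, and it is a long-standing problem to give an elementary example. As recorded in \cite{BCGO}, the known examples come from two constructions: Gromov's random groups \cite{Gr} and Osajda's graphical small cancellation groups \cite{Os}. Both impose a sequence of labelled graphs of large girth as relations on a free group. Sapir's aspherical manifolds \cite{Sa} and Osajda's residually finite examples \cite{OsRF} build on these constructions, the latter with the help of theorems of Agol and Wise.

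We give an example of a different kind. The \emph{wobbling group} $W(\Z)$ consists of the permutations $\gamma$ of $\Z$ with $\sup_i|\gamma(i)-i|<\infty$. It contains free groups \cite{vD}, but it retains several features of amenability. It has no infinite subgroup with property (T) \cite{JS}. Its action on $\Z$ is extensively amenable, which is the main step in Juschenko and Monod's proof that topological full groups of minimal Cantor $\Z$-systems are amenable \cite{JM}. To our knowledge it was not known whether $W(\Z)$ is exact. Theorem \ref{main} shows that it is not.

\begin{thm*}
The group $W(\Z)$ has a finitely generated, residually finite subgroup without property A.
\end{thm*}

The group acts on a disjoint union of finite labelled paths, built by iterating substitutions. Each substitution makes $K$ distinguishable copies of every path, and replaces an edge by $R$ edges in series. As in an electrical network, this multiplies energies by $K/R$. We use this factor twice. First, we construct nearly invariant probability measures on a $G$-set with locally finite stabilisers. Property A would give an almost equivariant field of vectors, with support of bounded size, over these measures. Second, we show that undoing a substitution divides the energy of such a field by the same factor, up to errors that we can sum. The field therefore survives to a level where the group acts like a free product on sets of the relevant size, which is impossible.

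Several ingredients have precedents. The product measures of Section 2 are adapted from those used to prove amenability in \cite{JM,JNS}. The use of commutators to isolate patterns follows Matui \cite{Ma}, and the detection of reduced words on paths is the classical device used in \cite{vD,EM}. Renormalising along a wreath recursion goes back to Bartholdi and Vir\'ag \cite{BV} and Kaimanovich \cite{Ka}, who used it to prove amenability. Lemma \ref{series} is a variant, for simultaneous transpositions, of the series law for the interchange process; compare \cite{CLR}. The proofs below do not depend on these papers.

\section{Strips and substitutions}

We use six \emph{letters}: the \emph{neutral} letters $0,1,2,3$, and the letters $a,t$.

\begin{defn}
A \emph{strip} is a finite path, oriented from left to right, with edges labelled by letters. Adjacent edges must have different labels, at least one of them neutral. Vertices are called \emph{sites}. The \emph{fibre} over a site $i$ is $\{i\}\times\{1,\dots,6\}$, and its elements $(i,q)$ are called \emph{points}.
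\end{defn}

Let $\cS$ be a countable disjoint union of strips. For a set $I$ of sites, let $A(I)$ be the group $\Alt(6)$ acting in the same way on each fibre over $I$, and trivially elsewhere. For a set $Z$ of disjoint edges, let $E(Z)$ be the group $\Alt(12)$ acting in the same way on the pair of fibres at the ends of each edge of $Z$. It contains the involution $s(Z)$ exchanging the two fibres and preserving $q$, and the involution $x(Z)$ which does this only for $q=1,2$.

Let $Z_c$ be the set of edges labelled $c$, and put $s_c=s(Z_c)$ and $x_c=x(Z_c)$. Let $\Sigma_0$ consist of the involutions of the four groups $E(Z_c)$ with $c$ neutral, and let $\Sigma=\Sigma_0\cup\{x_a,x_t\}$. We regard $\Sigma$ as an index set independent of $\cS$, and write $G(\cS)$ for the permutation group it generates.

Let $K=2^w$, where the large integer $w$ will be fixed shortly, and let $m=2w+5$. Consider triples $(c,j,k)$ with $c$ a letter, $0\le j\le 2K$ and $1\le k\le K$. Encode each as a string $\beta\in\{1,2\}^m$, using separate groups of $3$, $w+2$ and $w$ digits for the three entries. The corresponding \emph{segment} is the path labelled
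\[
U(c,j,k)=3\,0\,\beta_1\,0\,\beta_2\cdots0\,\beta_m .
\]
A \emph{rule} assigns to each letter $c$ a word $b_1\cdots b_l$ in $a,t$. Given a rule, the \emph{substitution of type $k$} replaces each edge labelled $c$ by a path labelled
\[
U(c,0,k)\,b_1\,U(c,1,k)\cdots b_l\,U(c,l,k),
\]
which we call a \emph{$c$-path}. The ends of these paths are the \emph{old} sites. We need three rules.
\[
\begin{array}{l|ccc|cc}
 & c\text{ neutral} & c=a & c=t & R_a & R_t\\ \hline
\text{switch} & t & a^{K/2}t & a^{K/2}t & K/2 & K/2\\
\text{long} & \text{empty} & a^{K/2} & t^{2K} & K/2 & 2K\\
\text{short} & \text{empty} & a^{K/2} & t & K/2 & 1
\end{array}
\]
For $c\in\{a,t\}$, the first $R_c$ non-neutral edges of a $c$-path are called \emph{principal}.

Let $D$ be a large integer and put
\[
d_1=D,\qquad p_n=2d_n+2,\qquad d_{n+1}=3p_n .
\]
\emph{Step} $d\ge D$ uses the switch rule if $d=d_n$, the long rule if $d_n<d<p_n$, and the short rule if $p_n\le d<d_{n+1}$. Its substitutions are denoted $\sigma_{d,k}$.

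Let $N_1,N_2,\dots$ be positive integers, to be specified in Section 5. Let $\cT_{d_n}$ consist of one copy of each strip in the letters $0,1,2$ with between $1$ and $N_n$ edges. For other $d$ let $\cT_d$ be empty. Define $\cS_d$ to be the disjoint union of all the strips $\sigma_{d,k_d}\cdots\sigma_{e-1,k_{e-1}}(T)$ with $e\ge d$ and $T\in\cT_e$. Thus
\[
\cS_d=\cT_d\sqcup\bigsqcup_{k=1}^K\sigma_{d,k}(\cS_{d+1}).
\]
Put $G_d=G(\cS_d)$. Our example is $G=G_D$.

For $\gamma\in G_{d+1}$, let $\gamma^{(k)}$ act as $\gamma$ on the fibres over the old sites of $\sigma_{d,k}(\cS_{d+1})$, and trivially on all other points of $\cS_d$. Put $\hat\gamma=\gamma^{(1)}\cdots\gamma^{(K)}$.

\begin{lemma}\label{decode}
The following hold in $G_d$, with absolute implied constants.
\begin{enumerate}
\item Let $Z$ consist of the $i$th edges of all $c$-paths, or of all $c$-paths of one type. If these edges are neutral, each element of $E(Z)$ is a word of length $O(w^3)$ in $\Sigma_0$. If they are labelled $b\in\{a,t\}$, the same holds with $\Sigma_0\cup\{x_b\}$.
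\item Let $z\in\Sigma$ be a generator of $G_{d+1}$ belonging to the letter $c$. Then $z^{(k)}$ and $\hat z$ are words in $\Sigma_0$ and those $x_b$ for which $b$ occurs in the word assigned to $c$. Their lengths are bounded in terms of $w$, and are at most $\ell=O(w^4)$ if $c$ is neutral.
\end{enumerate}
In particular $G_d$ contains $G_{d+1}^K$.
\end{lemma}

\begin{proof}
We use two operations. First, every element of $\Alt(6)$ is a commutator, so every element of $A(I\cap I')$ is the commutator of an element of $A(I)$ and an element of $A(I')$. Second, applying $s_3,s_0,s_1s_2,s_0,s_1s_2,\dots$ in turn carries the initial fibre of each segment along that segment. Hence conjugation by a word of length $O(m)$ passes between the groups $A(\cdot)$ at any two positions of a given set of segments.

The initial sites of the segments are the left ends of the edges labelled $3$, so their group lies in $E(Z_3)$. Move it to the left end of the edge $\beta_i$, intersect with the left ends of $Z_1$ or $Z_2$, and move back. With length $O(m)$ we obtain the group at the initial sites of the segments with a prescribed $i$th digit. Intersecting at most $m$ such sets by balanced commutators multiplies the length by at most $4^{\lceil\log_2m\rceil}\le4m^2$. So with length $O(m^3)$ in $\Sigma_0$ we obtain the group at any one position of the segments with prescribed $(c,j)$, or with prescribed $(c,j,k)$.

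This applies to the sets $I^-,I^+$ of left and right ends of $Z$. Let $y=x_1x_2$ if the edges of $Z$ carry digits, and otherwise let $y=x_b$ where $b$ is their label. Then $y$ agrees with $x(Z)$ over $I^-\cup I^+$. The groups $A(I^-)$, $A(I^+)$ and $yA(I^-)y^{-1}$ generate $E(Z)$, since they contain $3$-cycles whose supports connect all twelve points. This proves (1).

For (2), take the element corresponding to $z$ on the first edges of the relevant $c$-paths. Conjugate it successively by $s(Z)$ for their second, third, \dots, last edges. If $c$ is neutral there are only $O(m)$ edges.
\end{proof}

We now fix $w$ so large that $K\ge32\ell^2$. From here on, $C$ denotes a positive constant which may change from line to line, and \emph{bounded} means bounded by such a constant unless we say otherwise. These constants may depend on $w$, but never on $D$, $d$, $n$ or the sequence $(N_i)$. We assume throughout that $D$ is large compared with them. We write
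\[
g=g_d=2^{-d},\qquad\delta=\delta_d=g^{1/4},\qquad\omega=\omega_d=g^{5/4}.
\]

\section{Nearly invariant measures}

Let $\cY_d$ be the $G_d$-set of all \emph{colourings} of the points of $\cS_d$ by natural numbers. Restriction to the old sites of each type gives $\cY_d=\cY_{d+1}^K\times\cY_d'$, where $\cY'_d$ is the set of colourings of the remaining points.

\begin{prop}\label{measures}
For each $n$ there are finitely supported probability measures $\mu_d$ on $\cY_d$, for $D\le d\le d_n$, with the following properties.
\begin{enumerate}
\item Each colouring in the support of $\mu_D$ has locally finite stabiliser.
\item For $d<d_n$ we have $\mu_d=\mu_{d+1}^{\otimes K}\otimes\mu'_d$ for some measure $\mu'_d$ on $\cY'_d$.
\item The measure $\mu_d$ is invariant under $\Sigma_0$ and $x_t$, and
\[
\bigl\|(x_a\mu_d-(1+\delta)\mu_d)_+\bigr\|_1\le C\omega .
\]
\end{enumerate}
\end{prop}

\begin{proof}
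Write $p=p_n$. Delete the edges labelled $t$ from $\cS_p$ and give the components distinct non-zero colours. There is a bound, depending on the parameters, for the sizes of these components. Indeed all but finitely many strips of $\cS_p$ have passed through the switch step $d_{n+1}$, which puts a $t$ into every edge, and then through $d_{n+1}-p$ short steps, which preserve these letters.

For $d\le p$, a \emph{gate} is a path in $\cS_d$ obtained by substitution from an edge of $\cS_p$ labelled $t$. Its \emph{kind} is the sequence of types used. Distinct gates are disjoint, and gates of the same kind are identical as labelled paths. Each gate inherits a left colour and a right colour.

We define the \emph{active} edges of a gate recursively. At depth $p$ its single edge is active. At depth $d<p$ the active edges are the principal edges of the paths which replace active edges. Let $L$ be the number of active edges in a gate, and $J$ the number of kinds. For $d\le d_n$ all active edges are labelled $a$, and
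\[
J=K^{p-d},\qquad L=(2K)^{d_n+1}(K/2)^{d_n+1-d},\qquad\text{so}\qquad J/L=g,\quad J/L^2\le g^2 .
\]

Put $\theta_j=\sin^2(\pi j/2L)$. For each kind, and each point of a model gate of that kind, choose an independent bit. It equals $1$ with probability $\theta_j$, where $j$ is the number of active edges to the left of the point. In every gate of that kind, give the point the right colour if its bit is $1$ and the left colour otherwise. Points outside the gates inherit the colour of their component in $\cS_p$. The finitely many strips which do not come from $\cS_p$ receive the colour $0$. Let $\mu_d$ be the law of this colouring.

The sizes of the colour classes have a common finite bound. So each stabiliser embeds in a power of a finite symmetric group, which proves (1). A substitution does not change the ratio $j/L$ at an old site, and distinct types use distinct bits. This proves (2).

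The two fibres of an edge outside the gates almost surely have a single colour. The bits at the two ends of an inactive edge in a gate have the same law. This gives invariance under $\Sigma_0$ and $x_t$. It also shows that $x_a\mu_d$ comes from a product measure on the bits in which, for each $j$, at most $4J$ parameters $\theta_j$ have been replaced by $\theta_{j\pm1}$. Undoing the replacements with $j=0$ or $j=L$ changes this measure by at most $CJ/L^2\le Cg^2$ in norm.

For $0<j<L$ put $i=\min(j,L-j)$. Then $\theta_j(1-\theta_j)\ge i^2/L^2$ and $|\theta_{j\pm1}-\theta_j|\le Ci/L^2$. So the likelihood ratio $\lambda_b$ of such a bit $b$ has mean $1$ and satisfies
\[
\mathbb E(\lambda_b-1)^2\le C/L^2,\qquad\mathbb E(\lambda_b-1)^4\le C/(i^2L^2).
\]
Let $\lambda=\prod_b\lambda_b$ and $\alpha_r=\sum_b\mathbb E(\lambda_b-1)^r$. Then $\alpha_2\le Cg$, $\alpha_4\le Cg^2$, and $\sum_b\mathbb E|\lambda_b-1|^3\le\alpha_2+\alpha_4$. By independence,
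\[
\mathbb E\lambda^s=1+\tbinom s2\alpha_2+\tbinom s3\alpha_3+\tbinom s4\alpha_4+O(g^2)\qquad(s=0,\dots,4).
\]
The fourth difference in $s$ gives $\mathbb E(\lambda-1)^4\le Cg^2$. Hence $\mathbb E(\lambda-1-\delta)_+\le C\delta^{-3}g^2=C\omega$, which proves (3).
\end{proof}

We use (3) in the following form. Let $\bar\mu$ be an average of translates $\gamma\mu_d$ by elements of bounded word length, and let $F$ be a function with $0\le F\le C$. Applying (3) along words for $\gamma$ and $\gamma^{-1}$ gives
\begin{equation}\label{compare}
\Bigl|\int F\,d\bar\mu-\int F\,d\mu_d\Bigr|\le C\delta\int F\,d\mu_d+C\omega .
\end{equation}

\section{An inequality for the symmetric group}

The next lemma controls the cost of crossing a substituted edge. It will be iterated, so the exact constant matters.

\begin{lemma}\label{series}
Divide $\{1,\dots,N\}$ into $R+1\ge2$ consecutive blocks, each with at least four elements. Let $B\le\Sym(N)$ be the subgroup preserving every block. Let $x$ be the product of the $R$ transpositions which exchange the last element of a block with the first element of the next, and let $\tau=(1\ N)$. Let $S$ be the average over the subgroup fixing $1$ and $N$. Then every $B$-invariant vector $u$ of a unitary representation of $\Sym(N)$ satisfies
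\[
\|(\tau-1)Su\|^2\le R\,\|(x-1)u\|^2 .
\]
\end{lemma}

\begin{proof}
We may assume the representation is irreducible. The group $\Sym(N-2)\times\langle\tau\rangle$ acts on the range of $(\tau-1)S$ by $1\otimes\operatorname{sgn}$. By Frobenius reciprocity this range is zero unless the representation occurs in the space of antisymmetric $N\times N$ matrices. That space is the sum of the matrices $(f_i-f_j)$ and the antisymmetric matrices with zero row sums. It therefore suffices to treat $\mathbb C^N$ and the second summand.

If $f\in\mathbb C^N$ is constant on blocks, the left side is $2|f_1-f_N|^2$, while $\|(x-1)f\|^2$ is twice the sum of the squares of the $R$ jumps of $f$. The inequality is then Cauchy--Schwarz.

Let $U$ be antisymmetric and $B$-invariant with zero row sums, and put $\alpha=U_{1N}$. For $1<i,j<N$ we have
\[
(SU)_{1N}=\alpha,\qquad(SU)_{Ni}=-(SU)_{1i}=\frac{\alpha}{N-2},\qquad(SU)_{ij}=0 .
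\]
Thus $\|(\tau-1)SU\|^2=8|\alpha|^2(1+\frac2{N-2})\le12|\alpha|^2$. The indices $N-2,N-1,N$ are fixed by $x$. Each of the corresponding columns of $U$ is constant on blocks, with value $\alpha$ on the first block and $0$ on the last. By the first case each contributes at least $2|\alpha|^2/R$ to $\|(x-1)U\|^2$. The three corresponding rows contribute as much again, on different entries. The total is at least $12|\alpha|^2/R$.
\end{proof}

\section{Undoing a substitution}

Fix $n$ and the measures of Proposition \ref{measures}.

\begin{defn}
A \emph{field} at depth $d$ is a map $u:\cY_d\to\ell^2(\Omega;\cH)$ with $\|u(y)\|\le1$ for all $y$, where $\Omega$ is a free $G_d$-set and $\cH$ is a Hilbert space. It has \emph{size} at most $V$ if some set of at most $V$ elements of $\Omega$ contains the support of every $u(y)$.
\end{defn}

The group acts by $(\gamma u)(y)=\gamma\cdot u(\gamma^{-1}y)$. Norms of such maps are taken in $L^2(\mu_d)$ unless another measure is shown. The \emph{mass} of $u$ is $\|u\|^2$, and its \emph{energies} are
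\[
e(u,\gamma)=\|\gamma u-u\|^2,\qquad e_0=\max_{z\in\Sigma_0}e(u,z),\qquad e_a=e(u,x_a),\qquad e_t=e(u,x_t).
\]
Put $e_*=e_0+e_t$ if $d$ is a switch step, and $e_*=e_0$ otherwise. For a word $\gamma=z_1\cdots z_l$, telescoping gives
\begin{equation}\label{words}
\begin{aligned}
e(u,\gamma)&\le l^2\max_ie(u,z_i)&&\text{if no $z_i$ is $x_a$},\\
e(u,\gamma)&\le C\bigl(\max_ie(u,z_i)+\omega\bigr)&&\text{if $l$ is bounded}.
\end{aligned}
\end{equation}
The first line uses invariance of $\mu_d$ and the second uses \eqref{compare}.

Let $D\le d<d_n$. We pass from depth $d$ to depth $d+1$ in two stages. The first averages over the interiors of the $a$-paths and $t$-paths.

\begin{lemma}\label{stage1}
For each field $u$ at depth $d$ of size at most $V$, there is a field $v$ at depth $d$ of size at most $CV$ with the following properties.
\begin{enumerate}
\item $\|v\|^2\ge\|u\|^2-C(e_0+e_a+e_t+\delta)$.
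\item $e(v,\gamma)\le2e(u,\gamma)+C\omega$ for all $\gamma\in G_{d+1}^K$.
\item Let $0<\eta\le1$. If $d$ is not a switch step, then for $c=a,t$,
\[
e(v,\hat x_c)\le(1+C\delta+C\eta)R_ce_c+C\eta^{-1}(e_*+\omega).
\]
At a switch step, the right side with $c=a$ bounds $e(v,\hat x_a)+e(v,\hat x_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c=a,t$, let $\Psi_c$ be the symmetric group on the positions of a $c$-path. It acts simultaneously on all $c$-paths, moving only the points with $q=1,2$. All these paths are disjoint. By Lemma \ref{decode}, $\Psi=\Psi_a\times\Psi_t$ is a subgroup of $G_d$ of bounded order, whose elements have bounded length. Let $\bar\mu$ be the average of $\mu_d$ over $\Psi$, so that $\Psi$ acts unitarily on $L^2(\bar\mu)$.

The principal edges divide a $c$-path into $R_c+1$ blocks. Let $B_c,S_c,\tau_c$ be as in Lemma \ref{series}, and note that $\tau_c=\hat x_c$. Put $S=S_aS_t$ and $v=Su$.

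Since $\|u\|_{\bar\mu}^2-\|v\|_{\bar\mu}^2=\|u-Su\|_{\bar\mu}^2$, assertion (1) follows from \eqref{compare} and \eqref{words}. The group $G_{d+1}^K$ moves only points over old sites, so it commutes with $S$. Assertion (2) therefore follows from convexity and \eqref{compare}.

Let $\bar u$ be the average of $u$ over $B_a\times B_t$. This group is generated by the transpositions along non-principal edges. Those edges are neutral, except for one edge labelled $t$ in each path at a switch step. Lemma \ref{decode}, \eqref{compare} and \eqref{words} give
\begin{equation}\label{ubar}
\|u-\bar u\|_{\bar\mu}^2\le C(e_*+\omega).
\end{equation}
If $d$ is not a switch step, then $x_c$ is the element $x\in\Psi_c$ of Lemma \ref{series}, so
\[
\|(\tau_c-1)S\bar u\|_{\bar\mu}^2\le R_c\|(x_c-1)\bar u\|_{\bar\mu}^2 .
\]
At a switch step we have $R_a=R_t$ and $x_a=x'x''$, where $x'\in\Psi_a$ and $x''\in\Psi_t$ are the two elements given by that lemma. Since $S_t=S_t(1+x'')/2$,
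\[
\|(\tau_a-1)S\bar u\|_{\bar\mu}^2\le R_a\|(x'-1)S_t\bar u\|_{\bar\mu}^2\le R_a\bigl\|(x'-1)\tfrac{1+x''}2\bar u\bigr\|_{\bar\mu}^2 .
\]
The symmetric inequality holds for $\tau_t$. Decomposing into joint eigenspaces of $x',x''$ shows that the two upper bounds add up to $R_a\|(x_a-1)\bar u\|_{\bar\mu}^2$.

In either case, replace $\bar u$ by $u$ on both sides, using \eqref{ubar} and $(\alpha+\beta)^2\le(1+\eta)\alpha^2+2\eta^{-1}\beta^2$. Then replace $\bar\mu$ by $\mu_d$, using \eqref{compare}. This proves (3).
\end{proof}

The second stage separates the $K$ types and gains a factor $K$ in energy.

\begin{lemma}\label{stage2}
Let $v$ be a field at depth $d$ of size at most $V$. For $z\in\Sigma$ let $r_z\ge1$, and put $f_z=\max_ke(v,z^{(k)})$. There is a field $u'$ at depth $d+1$, of size at most $V\exp(C\max_zr_z)$, such that
\begin{align*}
\|u'\|^2&\ge\|v\|^2-C\sum_zr_zf_z,\\
K\,e(u',z)&\le(1+C\delta)\,e(v,\hat z)+C(\delta+r_z^{-1/2})f_z+C\omega\qquad(z\in\Sigma).
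\end{align*}
\end{lemma}

\begin{proof}
Write $y_k\in\cY_{d+1}$ for the $k$th coordinate of $y\in\cY_d$, and define
\[
(\Pi_{z,k}F)(y)=\frac{\mu_{d+1}(y_k)\,F(y)+\mu_{d+1}(zy_k)\,(z^{(k)}F)(y)}{\mu_{d+1}(y_k)+\mu_{d+1}(zy_k)},
\]
using equal weights if the denominator vanishes. As $\mu_d$ is a product, this is the orthogonal projection of $L^2(\mu_d)$ onto the $z^{(k)}$-invariant maps. It preserves pointwise bounds, and it commutes with the projections and group elements of every other type. Also $\|(1-\Pi_{z,k})v\|^2\le f_z$. Put
\[
r=\Bigl\lceil\sum_zr_z\Bigr\rceil,\qquad T_k=1-\frac1r\sum_zr_z(1-\Pi_{z,k}),\qquad W_k=\prod_{j\ne k}T_j^r,\qquad v_k=W_kv .
\]
The $T_j$ are commuting convex combinations of projections. Hence $1-W_k^2\le2r\sum_j(1-T_j)$, and so
\[
\|v_k\|^2\ge\|v\|^2-2K\sum_zr_zf_z .
\]
Moreover $r_z(1-\Pi_{z,j})\le r(1-T_j)$, which gives
\begin{equation}\label{smooth}
r_z\|(1-\Pi_{z,j})T_j^r\|^2\le\max_{0\le\lambda\le1}r(1-\lambda)\lambda^{2r}\le1 .
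\end{equation}

Fix $z$, and put $F_k=(z^{(k)}-1)v$ and $P_k=\prod_{j\ne k}\Pi_{z,j}$. By \eqref{smooth}, $\|W_k(1-P_k)\|\le Kr_z^{-1/2}$. Therefore
\[
e(v_k,z^{(k)})=\|W_kF_k\|^2\le\|P_kF_k\|^2+Cr_z^{-1/2}f_z .
\]
Let $\bar\mu$ be the average of $\mu_d$ over the group generated by the commuting involutions $z^{(j)}$, and let $\bar P_k=\prod_{j\ne k}(1+z^{(j)})/2$. The map $P_kF_k$ is pointwise bounded by $2$ and is invariant under $z^{(j)}$ for $j\ne k$. Among maps with this invariance, $\bar P_kF_k$ is closest to $F_k$ in $L^2(\bar\mu)$. So \eqref{compare} gives
\begin{align*}
\|P_kF_k\|^2&=\|F_k\|^2-\|F_k-P_kF_k\|^2\\
&\le\|F_k\|_{\bar\mu}^2-\|F_k-P_kF_k\|_{\bar\mu}^2+C\delta f_z+C\omega\\
&\le\|\bar P_kF_k\|_{\bar\mu}^2+C\delta f_z+C\omega .
\end{align*}
Now $\bar P_kF_k$ is the component of $(\hat z-1)v$ in the joint eigenspace on which $z^{(k)}=-1$ and every other $z^{(j)}=1$. These $K$ eigenspaces are orthogonal. Summing over $k$ and using \eqref{compare} again,
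\[
\sum_ke(v_k,z^{(k)})\le(1+C\delta)\,e(v,\hat z)+C(\delta+r_z^{-1/2})f_z+C\omega .
\]

Finally, single out the $k$th coordinate and write $\mu_d=\mu_{d+1}\otimes\nu_k$. Regard $v_k$ as a map from $\cY_{d+1}$ to $\ell^2(\Omega;L^2(\nu_k;\cH))$, and let $\gamma\in G_{d+1}$ act on this copy of $\Omega$ as $\gamma^{(k)}$. This action is free. Then $u'=K^{-1/2}\bigoplus_kv_k$ is a field on $K$ copies of $\Omega$. Its mass and energies are the averages of those just estimated, and its size is at most $K(|\Sigma|+1)^{Kr}V$.
\end{proof}

Combining the two stages gives the recursion that we shall iterate. Primes denote the energies of $u'$.

\begin{prop}\label{step}
There is a constant $\rho\ge1$ with the following property. Let $u$ be a field at depth $d$ of size at most $V$. Let $r_a,r_t\ge\rho$, with $r_a=r_t$ at a switch step. Then there is a field $u'$ at depth $d+1$, of size at most $V\exp(C(r_a+r_t))$, such that
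\begin{align}
e_0'&\le\tfrac14e_*+C\omega,\label{rec0}\\
e_c'&\le(1+C\delta+Cr_c^{-1/2})\frac{R_c}K\,e_c+Cr_c^{1/2}(e_*+\omega)\qquad(c=a,t),\label{recc}\\
\|u'\|^2&\ge\|u\|^2-C\delta-C\sum_{c=a,t}r_c(e_c+e_0+\omega).\label{recm}
\end{align}
At a switch step, \eqref{recc} is replaced by the statement that its right side with $c=a$ bounds $e'_a+e'_t$. At a short step, the coefficient of $e_t$ in \eqref{recc} is at most $\frac14$.
\end{prop}

\begin{proof}
Apply Lemma \ref{stage1}, and then Lemma \ref{stage2} with $r_z=\rho$ for $z\in\Sigma_0$ and $r_{x_c}=r_c$. By Lemma \ref{decode}(2), Lemma \ref{stage1}(2) and \eqref{words},
\[
e(v,\hat z),\ f_z\le2\ell^2e_*+C\omega\quad(z\in\Sigma_0),\qquad f_{x_c}\le C(e_c+e_*+\omega).
\]
At a switch step the last bound holds for both values of $c$ with $e_a$ in place of $e_c$. These bounds give \eqref{recm}. Together with Lemma \ref{stage1}(3) for $\eta=r_c^{-1/2}$, they give \eqref{recc}. They also give
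\[
e_0'\le\bigl(2\ell^2/K+C\delta+C\rho^{-1/2}\bigr)e_*+C\omega .
\]
None of these constants depends on $\rho$. Since $K\ge32\ell^2$, both \eqref{rec0} and the last assertion hold once $\rho$ and $D$ are large.
\end{proof}

\section{Failure of property A}

Under Proposition \ref{step}, $e_a$ is roughly halved at each step. The energy $e_t$ roughly doubles at each long step and then decays during the short steps. Each such cycle costs some mass. The total cost is small because, at a switch step, the new value of $e_t$ is paid for out of $e_a$.

\begin{prop}\label{descent}
If $D$ is sufficiently large, there are integers $V(n)$, independent of the sequence $(N_i)$, with the following property. Take the measures of Proposition \ref{measures} for $n$. Suppose there is a field at depth $D$ of size at most $n$ and mass $1$, with $e_0,e_a,e_t\le2^{-2D}$. Then there is a field at depth $d_n$ of size at most $V(n)$ and mass at least $\frac12$, with $e_0\le2^{-D}$.
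\end{prop}

\begin{proof}
For $d_i<d\le p_i$ put $h_d=2^{d-p_i}$. Then $g_d\le h_d\le1$, and $h_d=g_d$ for $d=d_i+1$. Apply Proposition \ref{step} for $d=D,\dots,d_n-1$ with
\[
r_a=g_d^{-1/5},\qquad
r_t=\begin{cases}g_d^{-1/5}&\text{at switch steps},\\ \rho h_d^{-1/5}&\text{at long steps},\\ \rho&\text{at short steps}.\end{cases}
\]
The resulting bound $V(n)$ on the size does not involve $(N_i)$. Write $e_0(d),e_a(d),e_t(d),e_*(d)$ for the energies at depth $d$.

We first claim that
\begin{equation}\label{small}
e_*(d)\le g_d^{6/5}\qquad(D\le d\le d_n).
\end{equation}
This holds at $d_1=D$. Suppose it holds at $d_i$, where $i<n$. Since $2^{5/4}<4$, \eqref{rec0} gives
\[
e_0(d)\le4^{-(d-d_i)}g_{d_i}^{6/5}+C\omega_d\qquad(d_i<d\le d_{i+1}).
\]
The first term is at most $2^{-4/5}g_d^{6/5}$, so for large $D$ the claim holds when $d_i<d<d_{i+1}$. For $d\ge p_i$ the first term is at most $2^{-8d/5}$, and so $e_0(d)\le C\omega_d$. At the short steps, \eqref{recc} therefore gives
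\begin{equation}\label{fall}
e_t(d)\le4^{-(d-p_i)}e_t(p_i)+C\omega_d\qquad(p_i\le d\le d_{i+1}).
\end{equation}
All energies are at most $4$, and $d_{i+1}=3p_i$. Hence $e_*(d_{i+1})\le C\omega_{d_{i+1}}\le g_{d_{i+1}}^{6/5}$. This proves \eqref{small}, and with it the required bound on $e_0$.

Next put
\[
\xi_i=\frac{e_t(d_i+1)}{g_{d_i+1}},\qquad\Theta_d=\frac{e_a(d)}{g_d}+\sum_{i:\,d_i<d}\xi_i .
\]
We have $R_a/K=\frac12$. So \eqref{recc}, in its switch form where appropriate, and \eqref{small} give
\[
\Theta_{d+1}\le(1+Cg_d^{1/10})\Theta_d+Cg_d^{1/10}.
\]
Since $\Theta_D\le2^{-D}$, it follows that $\Theta_d\le C2^{-D/10}$ for all $d$. In particular
\begin{equation}\label{budget}
e_a(d)\le g_d,\qquad\sum_{i<n}\xi_i\le C2^{-D/10}.
\end{equation}
At a long step $R_t/K=2=h_{d+1}/h_d$, so \eqref{recc} and \eqref{small} give
\[
\frac{e_t(d+1)}{h_{d+1}}\le(1+Ch_d^{1/10})\frac{e_t(d)}{h_d}+Cg_d^{1/10}.
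\]
The sum of $h_d^{1/10}$ over $d_i<d<p_i$ is bounded. Thus $e_t(d)\le C(\xi_i+g_{d_i}^{1/10})h_d$ for $d_i<d\le p_i$. Using \eqref{small} at the switch step and \eqref{fall} at the short steps, we obtain
\[
\sum_{d_i\le d<d_{i+1}}r_t\,e_t(d)\le C(\xi_i+g_{d_i}^{1/10}).
\]
The other terms lost in \eqref{recm} add up to at most $Cg_d^{1/4}$ at step $d$. By \eqref{budget} the total loss of mass is at most $C2^{-D/10}$, which is less than $\frac12$ for large $D$.
\end{proof}

Fix such a $D\ge8$, and complete the definition of $G$ by setting $N_n=V(n)$.

\begin{thm}\label{main}
The group $G$ is a finitely generated, residually finite subgroup of $W(\Z)$, and it does not have property A.
\end{thm}

\begin{proof}
List the points of $\cS_D$ strip by strip, and fibre by fibre from left to right. This identifies them with $\N\subset\Z$, and each generator moves each point by at most $11$. Thus $G\le W(\Z)$. The action is faithful and all its orbits are finite, so $G$ is residually finite.

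Suppose that $G$ has property A. Take $F$ and $f$ as in Definition \ref{defA} with $\varepsilon=2^{-2D}$. Choose $n\ge|F|$, and take the corresponding measures from Proposition \ref{measures}. The map $\psi(\gamma)=\gamma f(\gamma^{-1})$ takes values in $\Prob(F)$, and $\|\psi(z\gamma)-z\psi(\gamma)\|_1\le\varepsilon$ for $z\in\Sigma$.

In each orbit meeting the support of $\mu_D$ choose a colouring $y_0$. Its stabiliser $H$ is locally finite, and so has a left invariant mean. Let $\bar\psi(\gamma y_0)\in\Prob(F)$ be the mean of $\psi(\gamma h)$ over $h\in H$. This is well defined, and $\|\bar\psi(zy)-z\bar\psi(y)\|_1\le\varepsilon$. Put $u(y)=\bar\psi(y)^{1/2}\in\ell^2(G)$ on these orbits and $u(y)=0$ elsewhere. Then $u$ satisfies the hypotheses of Proposition \ref{descent}.

Let $v:\cY_{d_n}\to\ell^2(\Omega;\cH)$ be the resulting field, and define
\[
\varphi(o)=\int\|v(y)(o)\|^2\,d\mu_{d_n}(y)\qquad(o\in\Omega).
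\]
Then $\|\varphi\|_1\ge\frac12$, and the support of $\varphi$ has at most $N_n$ elements. The generators $s_0,s_1,s_2\in\Sigma_0$ preserve $\mu_{d_n}$, so Cauchy--Schwarz gives $\|s_c\varphi-\varphi\|_1\le2\cdot2^{-D/2}$ for $c=0,1,2$.

A reduced word $s_{c_l}\cdots s_{c_1}$ in these three involutions, with $1\le l\le N_n$, is non-trivial in $G_{d_n}$. Indeed it carries the first fibre of the strip $c_1\cdots c_l\in\cT_{d_n}$ to the last. Since $\Omega$ is free, the Schreier graph of $s_0,s_1,s_2$ on $\Omega$ is $3$-regular and has girth greater than $N_n$. Every subset $A$ of the support of $\varphi$ therefore spans a forest, and at least $|A|$ edges leave it. Applying this to the superlevel sets of $\varphi$ gives
\[
\tfrac12\le\|\varphi\|_1\le\sum_{c=0}^2\|s_c\varphi-\varphi\|_1\le6\cdot2^{-D/2},
\]
a contradiction.
\end{proof}

The \emph{topological full group} of an action consists of the homeomorphisms which agree locally with elements of the acting group. Exactness passes to subgroups, so we obtain the following.

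\begin{corollary}
\begin{enumerate}
\item The group of bounded displacement permutations of any infinite, connected, locally finite graph is not exact.
\item There is a $\Z$-subshift with a dense orbit whose topological full group is not exact.
\item There is a free minimal action of $\Z^2$ on the Cantor set whose topological full group is not exact.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $G$ act along an infinite ray.

For (2), label $i\in\Z$ by the vector $(z(i)-i)_{z\in\Sigma}$. This sequence takes finitely many values. It vanishes for $i<0$ but not everywhere, so it is not periodic. On its orbit closure let $z$ act by the shift recorded at the origin. These maps are continuous and reproduce the action of $G$ on a dense orbit. They therefore generate a copy of $G$.

For (3), partition $\Z$ into infinitely many two-sided arithmetic progressions $I_1,I_2,\dots$. Fill each row of $\Z^2$ indexed by $I_j$ with the same periodic repetition of the labels of the $j$th strip. Every finite window recurs along a subgroup of finite index, so the orbit closure $X$ is minimal. Let the generators act by horizontal shifts as before. A word has zero total displacement at every point of $X$ if and only if it is trivial in $G$. A minimal subset of the product of $X$ with the $2$-adic odometer of $\Z^2$ is a free minimal Cantor system which factors onto $X$. Its topological full group therefore contains $G$.
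\end{proof}

\begin{remark}
Part (3) strengthens the conclusion of Elek and Monod \cite{EM} that such a full group can be non-amenable. By \cite{JM}, the subshift in (2) cannot be minimal. We do not determine whether $G$ embeds coarsely in Hilbert space, or whether the topological full group of a full shift is exact.
\end{remark}

\end{document}
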